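\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\title{Homotopy and disorder in statistical physics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Homotopy theory lists the topological defects that a spin system can support, but does not say which of them are needed to disorder it. We answer this question for smooth finite-range lattice models, for every order-parameter space $M=G/H$ with $G$ compact and connected, and in every dimension $d\ge2$. Some defect-free model has a regular symmetric Gibbs state with rapidly decaying correlations if and only if $\pi_k(M)$ is finite for all \emph{odd} $k<d$. When the condition fails, correlations cannot decay faster than an explicit power at any temperature. When it holds, neighbouring spins can be kept arbitrarily close while distant spins are exactly independent. For $O(n)$ and RP$^{n-1}$ models the condition is $d<n$ if $n$ is even and $d<2n-2$ if $n$ is odd.

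\medskip\noindent PACS: 02.40.Re; 05.20.-y; 05.50.+q; 64.60.-i
\end{abstract}
\tableofcontents

\section{Introduction}

If the order parameter of a $d$-dimensional medium takes values in a space $M$, its defects of dimension $d-k-1$ are classified by the homotopy group $\pi_k(M)$. Kenna's review \cite{Ke06} sets this classification beside the evidence that defects drive phase transitions, including simulations in which a transition disappears once they are suppressed. The classification tells us which defects \emph{can} occur. It leaves open whether any \emph{must} occur if the system is to be disordered.

For planar spins in two dimensions there is a theorem of Aizenman \cite{Ai94}, which follows a proposal of Patrascioiu and Seiler. If the neighbouring spins of a ferromagnet are kept within a small angle, the spin correlation exceeds a multiple of $|x|^{-2}$ on every scale, at any temperature. For non-Abelian symmetry the evidence is numerical or field-theoretic. Lau and Dasgupta found that the three-dimensional Heisenberg model stays ordered when monopoles are forbidden \cite{LaDa89}. With other constraints a paramagnet was found in \cite{KaMu93,MoVi04}, but its chirality correlations decay as $|x|^{-3}$ \cite{MoVi04}. Pace et al.\ argued that the disordered phase of the defect-free $S^2$ model is gapless in both three and four dimensions \cite{PaZh23}. In continuum field theory, mixed anomalies between the symmetry and the topological currents provide a physical argument for gaplessness \cite{DeHo20,Br20,ShSu25}.

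Here we prove a necessary and sufficient condition, which to our knowledge is the first. Defects are needed for disorder exactly when $\pi_k(M)$ is infinite for some odd $k<d$. Thus integer vortices and instantons make defects indispensable, while monopoles and $\Z_2$ vortices do not. In particular, the three- and four-dimensional Heisenberg models fall on opposite sides.

The result is formulated in section~\ref{basic}. Sections~\ref{fund} and~\ref{higher} establish the obstruction, and section~\ref{without} constructs a disordered state whenever the obstruction is absent. The $O(n)$ and RP$^{n-1}$ models are treated in section~\ref{On}, and section~\ref{conc} concludes.

\section{Basic notions}\label{basic}

Throughout, $d\ge2$, $G$ is a compact connected Lie group and $H$ is a closed subgroup with identity component $H_0$. The order-parameter space $M=G/H$ has positive dimension, an invariant metric and base point $o=H$.

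The spins $\sigma_v$, $v\in\Z^d$, take values in a compact manifold on which $G$ acts, preserving a smooth a priori measure. Usually this manifold is $M$, but the extra freedom allows auxiliary variables. It also lets us regard a periodic model as translation invariant, by treating a period cell as one site. Lattice translations are written $\tau_x$.

\begin{defn}
An interaction is a continuous $G$-invariant function $V$ of finitely many spins, with values in $(-\infty,+\infty]$, which is smooth where it is finite. The energy is $E=\sum_xV_x$, where $V_x=\tau_xV$. A configuration, on $\Z^d$ or in a box, is admissible if all the $V_x$ that it determines are finite.
\end{defn}

The inverse temperature is included in $V$. A Gibbs state is a probability measure on admissible configurations whose conditional densities in finite boxes are proportional to $e^{-E}$. The interaction need not be ferromagnetic.

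\begin{defn}\label{free}
A model is defect-free if each admissible $\sigma$ is assigned a map $\Phi_\sigma:\R^d\to M$ by a rule that commutes with $G$ and with lattice translations. For $x$ near the unit cube, $\Phi_\sigma(x)$ must be a smooth function of $x$ and of the admissible configuration in a fixed box.
\end{defn}

For example, suppose that the spins lie in $M$ and that those on each unit cube are forced to be close together. Embed $M$ in an orthogonal representation of $G$ \cite{Br72}, and put
\begin{equation}\label{interp}
s(x)=\sum_v\rho(x-v)\,\sigma_v .
\end{equation}
Here $\rho\ge0$ is smooth, even in each coordinate and supported in $(-1,1)^d$, and its translates sum to one. The nearest-point projection of $s(x)$ to $M$ is then such a rule.

\begin{defn}
A Gibbs state of a defect-free model is regular if each derivative of $V$, and the supremum over the unit cube of each derivative of $\Phi$, has finite moments of all orders.
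\end{defn}

Regularity limits how closely the state approaches the forbidden configurations. In section~\ref{On} it is verified for a natural model at all temperatures.

\begin{defn}
For a state $\mu$, let $\alpha_m(r)$ be the supremum of $|\mu(A\cap B)-\mu(A)\mu(B)|$, where $A$ depends on at most $m$ spins and $B$ on the spins at distance at least $r$ from these. The state is $\gamma$-clustering if $\alpha_m(r)=O(r^{-\gamma})$ for every $m$. It is invariant if it is preserved by $G$ and by translations. It is disordered if it is invariant and $\gamma$-clustering for every $\gamma$.
\end{defn}

Disorder in this sense excludes both long-range order and power-law correlations. For functions $f,g$ located as $A,B$ are, and $q>2$, Davydov's inequality \cite{Da68} gives
\begin{equation}\label{dav}
|\mathrm{Cov}(f,g)|\le C\,\alpha_m(r)^{1-2/q}\,\|f\|_q\|g\|_q .
\end{equation}
We can now state the main result, which follows from theorems~\ref{thmhigh} and~\ref{thmexist} below.

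\begin{thm}\label{main}
There is a defect-free model on $\Z^d$ with order-parameter space $M$ and a regular disordered Gibbs state if and only if $\pi_k(M)$ is finite for every odd $k<d$.
\end{thm}

We need some classical facts about a compact connected Lie group $K$ and its classifying space $BK$ \cite{FHT}. The groups $\pi_k(K)$ are finitely generated, and are finite for even $k$. The ring $H^*(BK;\R)$ is the ring $I(K)$ of invariant polynomials on the Lie algebra. An invariant is \emph{decomposable} if it is a sum, possibly empty, of products of two invariants of positive degree. The Hurewicz pairing identifies the invariants of degree $j$, modulo decomposable ones, with the dual of $\pi_{2j}(BK)\otimes\R=\pi_{2j-1}(K)\otimes\R$. This identification is natural in $K$.

In the exact sequence
\[
\pi_{2j-1}(H)\to\pi_{2j-1}(G)\to\pi_{2j-1}(M)\to\pi_{2j-2}(H)
\]
the last term is finite. If $\pi_{2j-1}(M)$ is infinite, the first map therefore has infinite cokernel. Passing to duals gives the following.

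\begin{lem}\label{poly}
If $\pi_{2j-1}(M)$ is infinite, some $p\in I(G)$ of degree $j$ is not decomposable, although its restriction is decomposable in $I(H_0)$.
\end{lem}

\section{The fundamental group}\label{fund}

For integer vortices no Hamiltonian is needed. The argument adapts the variance method used for height functions of colourings \cite{HSW17,ChTh26}, and the principle that bounded fluctuations force order \cite{AGL01}.

\begin{thm}\label{thmone}
Let $\pi_1(M)$ be infinite and let $\mu$ be any invariant state. Suppose that a measurable finite-range rule, commuting with $G$ and translations, almost surely gives a continuous map $\Phi:\R^d\to M$. If the lengths of the images of lattice edges have all moments, then $\mu$ is not $\gamma$-clustering for any $\gamma>2$.
\end{thm}

\begin{proof}
Suppose otherwise. By lemma~\ref{poly} with $j=1$, the image of $H$ in the torus $G/[G,G]$ is a proper closed subgroup. Some non-trivial character of $G$ is therefore trivial on $H$, and defines a map $u:M\to S^1$. Write $u\circ\Phi=e^{i\theta}$ with $\theta$ continuous, and restrict attention to a coordinate plane $\Z^2$.

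The increments $\theta(x+e_l)-\theta(x)$, $l=1,2$, are local and $G$-invariant. Let $c_l$ be their means. By (\ref{dav}) their covariances are $O(|x|^{-2-\epsilon})$, so their spectral densities $S_l$ are H\"older continuous. The increments sum to zero around each plaquette, whence
\[
|1-e^{ik_2}|^2S_1(k)=|1-e^{ik_1}|^2S_2(k).
\]
Approaching $k=0$ along the axes gives $S_1(0)=S_2(0)=0$. Hence $S_l=|1-e^{ik_l}|^2S$, where
\[
S=\frac{S_1+S_2}{|1-e^{ik_1}|^2+|1-e^{ik_2}|^2}
\]
is integrable. The variance of $\theta(ne_l)-\theta(0)$ is thus at most $4\int S$, for all $n$.

It follows that the cocycle $\theta(x)-\theta(0)-c\cdot x$ is bounded in the Hilbert space of real $G$-invariant square-integrable functions. The associated affine isometric action of $\Z^2$ fixes the circumcentre of an orbit, so the cocycle equals $\tau_xh-h$ for some $h$ in this space. Put $f=e^{i\theta(0)-ih}$. Then $\tau_xf=e^{ic\cdot x}f$, and $|\mu(\bar f\,\tau_xf)|=1$ for all $x\in\Z^2$. However, $f$ transforms by a non-trivial character of $G$, so $\mu(f)=0$. Approximating $f$ by local functions, clustering gives $\mu(\bar f\,\tau_xf)\to0$, a contradiction.
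\end{proof}

The theorem covers the $XY$ and step models with zero vorticity on every plaquette. There the angles lift to a real function with bounded increments, which may be interpolated multilinearly. For $d\le3$, only $\pi_1$ enters theorem~\ref{main}, so the obstruction holds for discontinuous interactions too.

\section{The higher homotopy groups}\label{higher}

For the higher groups there is no height function. We study instead the response to an infinitesimal background gauge field. This is a rigorous lattice form of the anomaly argument of \cite{DeHo20,Br20,ShSu25}. The use of equivariant cohomology to gauge topological densities is standard in the continuum \cite{FiSt94}.

\begin{thm}\label{thmhigh}
Let $\pi_{2j-1}(M)$ be infinite and $2j\le d$. No regular invariant Gibbs state of a defect-free model is $\gamma$-clustering with $\gamma>j(d+1)+1$.
\end{thm}

Suppose that $\mu$ is such a state, and fix $\gamma'$ with $j(d+1)+1<\gamma'<\gamma$. We shall show that the polynomial $p$ of lemma~\ref{poly} is decomposable in $I(G)$. Distances are taken in the supremum norm.

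\subsection{Passing to a covering space}

The space $\tilde M=G/H_0$ is a finite cover of $M$. Since $\R^d$ is simply connected, $\Phi_\sigma$ has $|H/H_0|$ lifts $\tilde\Phi$ to $\tilde M$. Choose one uniformly.

Clustering makes $\mu$ ergodic. A translation-invariant event for $(\sigma,\tilde\Phi)$ thus contains an almost surely constant number of lifts, and such events form a finite algebra modulo null sets. Condition on one of its atoms, $A$, and call the resulting state $\tilde\mu$. It is ergodic and has marginal $\mu$. It is also $G$-invariant, because the connected group $G$ permutes the atoms continuously.

Up to null sets, $A$ is determined by $(\sigma,\tilde\Phi)$ outside any given box. To see this, approximate it by local events and translate them far away.

An \emph{observable} is a smooth function of the admissible spins and of the lift in a bounded region, such that it and all its derivatives have all moments. We write $\kappa$ for joint cumulants under $\tilde\mu$.

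\begin{lem}\label{cum}
Let $O$ be an observable located within a fixed distance of $\{0,y\}$. Let $f_1,\dots,f_n$, $1\le n\le j$, be observables depending only on the spins within a fixed distance of $x_1,\dots,x_n$ respectively. With $r=\max_i\dist(x_i,\{0,y\})$,
\[
|\kappa(O,f_1,\dots,f_n)|\le C(1+r)^{-\gamma'}\|O\|_q\prod_i\|f_i\|_q ,
\]
where $C$ and $q<\infty$ do not depend on $y$ or the $x_i$.
\end{lem}

\begin{proof}
For bounded $r$ use H\"older's inequality. Otherwise let $x_1$ attain the maximum. Among $j$ consecutive cubical shells about $x_1$, each of width $r/(2j)$, one contains no other $x_i$. Hence there is a cube $Q$ such that $O$ lies outside $Q$, and each $f_i$ lies either outside $Q$ or inside it at distance at least $cr$ from its boundary. The function $f_1$ lies inside.

Let $f$ be a product of outer variables and $g$ a product of inner ones. The exterior of $Q$ is connected, as $d\ge2$. The possible lifts there are therefore determined by the spins outside a slightly smaller cube. The average $f'$ of $1_Af$ over the lifts depends only on those spins, and $\mathrm{Cov}_{\tilde\mu}(f,g)$ is a fixed multiple of $\mathrm{Cov}_\mu(f',g)$.

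By (\ref{dav}) and H\"older's inequality, every joint moment thus factorises between the two groups, with an error of the stated order. The cumulant is a polynomial in these moments which vanishes when they factorise exactly.
\end{proof}

\subsection{Background gauge fields}

We recall Cartan's model of equivariant cohomology \cite{GuSt99}. An equivariant form $\omega$ is a $G$-equivariant polynomial map from the Lie algebra $\mathfrak g$ to differential forms on $\tilde M$. Write $\omega_i$ for its part of polynomial degree $i$. The total degree is the form degree plus $2i$. The differential is
\[
(\dd_G\omega)(\xi)=(\dd+\iota_\xi)\,\omega(\xi),
\]
where $\iota_\xi$ contracts with the vector field generating $e^{s\xi}$. For $\tilde M=G/H_0$ the cohomology ring is $I(H_0)$, and an element of $I(G)$ represents its own restriction. Lemma~\ref{poly} therefore gives
\begin{equation}\label{rel}
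p=\sum_b\omega^{(b)}\wedge\omega'^{(b)}+\dd_G\zeta ,
\end{equation}
where the $\omega^{(b)}$ and $\omega'^{(b)}$ are $\dd_G$-closed and have total degree less than $2j$.

Let $t_1,\dots,t_j$ be commuting variables with $t_i^2=0$. Every function of them is understood as its finite Taylor expansion, so no perturbed Gibbs state has to be constructed. Fix $\xi\in\mathfrak g$ and let $a=\sum_it_ia_i$. The $a_i$ are smooth real $1$-forms on $\R^d$ of at most linear growth, except that one of them may grow quadratically. Integrating along straight segments, set
\[
\sigma^{a,x}_v=\exp\Big(\xi\int_x^va\Big)\sigma_v,\qquad
V^a_x=V_x(\sigma^{a,x}),\qquad
\Phi^a(x)=\tilde\Phi_{\sigma^{a,x}}(x).
\]
To each $\omega$ we associate the random form on $\R^d$
\[
[\omega]^a=\sum_i(\dd a)^i\wedge
\Big((\Phi^a)^*\omega_i(\xi)+a\wedge(\Phi^a)^*\iota_\xi\omega_i(\xi)\Big).
\]
The form $\omega_i(\xi)$ is invariant under $e^{s\xi}$, so $\dd$ and $\iota_\xi$ anticommute on it. Together with $\iota_\xi^2=0$ and $a\wedge a=0$, this yields
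\begin{equation}\label{cw}
\dd[\omega]^a=[\dd_G\omega]^a,\qquad
[\omega\wedge\omega']^a=[\omega]^a\wedge[\omega']^a,\qquad
[p]^a=p(\xi)(\dd a)^j .
\end{equation}

For $\lambda=\sum_it_i\lambda_i$, let $\sigma^\lambda_v=e^{\lambda(v)\xi}\sigma_v$. We call a family of observables $O^a$, depending locally on $a$, \emph{covariant} if
\[
O^{a+\dd\lambda}(\sigma)=O^a(\sigma^\lambda).
\]
The $V_x^a$ are covariant because $V$ is $G$-invariant. So are the components of $[\omega]^a(x)$. Indeed $\Phi^{a+\dd\lambda}_\sigma=e^{-\lambda\xi}\Psi$ with $\Psi=\Phi^a_{\sigma^\lambda}$, and
$(e^{-\lambda\xi}\Psi)^*w=\Psi^*w-\dd\lambda\wedge\Psi^*\iota_\xi w$
for every form $w$ invariant under $e^{s\xi}$.

Put $U_x=V^a_x-V_x$ and define
\begin{equation}\label{resp}
\langle O\rangle_a=\sum_{n=0}^j\frac{(-1)^n}{n!}\sum_{x_1,\dots,x_n}
\kappa(O^a,U_{x_1},\dots,U_{x_n}).
\end{equation}
For $J\subset\{1,\dots,j\}$, the coefficient of $t_J=\prod_{i\in J}t_i$ is multilinear in the $a_i$, $i\in J$. Regularity bounds the norms appearing in lemma~\ref{cum} by $O(r^{j+1})$ in total. There are $O(r^{jd-1})$ terms at distance $r$, and so they contribute
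\begin{equation}\label{tail}
O\big(r^{\,jd+j-\gamma'}\big).
\end{equation}
This is summable. Thus (\ref{resp}) converges absolutely, and uniformly over fields with a common growth bound. If $a$ has compact support, (\ref{resp}) is the cumulant expansion of
\begin{equation}\label{ratio}
\tilde\mu(O^ae^{-U})\big/\tilde\mu(e^{-U}),\qquad U=\sum_xU_x .
\end{equation}

\begin{lem}\label{ward}
Let $O^a$ be covariant, and let each $\lambda_i$ be either smooth with compact support or a polynomial of degree at most two. Then $\langle O\rangle_{a+\dd\lambda}=\langle O\rangle_a$.
\end{lem}

\begin{proof}
First let $a$ and $\lambda$ have compact support. Let $D_i$ differentiate along the flow $\sigma_v\mapsto e^{s\lambda_i(v)\xi}\sigma_v$. For any observable $f$,
\begin{equation}\label{ibp}
\tilde\mu(D_if-fD_iE)=0 .
\end{equation}
To prove this, condition on the spins outside a large box and on the lift at a distant point. This decides whether $A$ occurs, and leaves a density proportional to $e^{-E}$ in the box. Multiply $f$ by a smooth cutoff $\chi(N^{-1}\sum V_x)$, the sum being over the terms that meet the box. The product is compactly supported in the admissible set, so we may integrate by parts. By regularity, the term in which $\chi$ is differentiated has expectation $O(1/N)$. Letting $N\to\infty$ gives (\ref{ibp}).

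The operators $e^{E}(1+t_iD_i)e^{-E}$ therefore preserve expectations. Their product sends $f(\sigma)$ to $f(\sigma^\lambda)e^{E(\sigma)-E(\sigma^\lambda)}$. By covariance it turns the numerator and denominator of (\ref{ratio}) for $a$ into those for $a+\dd\lambda$.

In general, cut off $a$ and $\lambda$ smoothly at distance $N$. The growth bounds hold uniformly in $N$, and (\ref{tail}) allows us to let $N\to\infty$.
\end{proof}

\subsection{Uniform fields}

Now take $a_i=x_{2i-1}\,\dd x_{2i}$, so that
\[
(\dd a)^j=j!\,t_1\cdots t_j\;\dd x_1\wedge\dots\wedge\dd x_{2j}.
\]
Let $O(x)$ be a form built from the $[\omega]$ by products, translations, contractions with constant vectors and integrals over a bounded parameter. It is covariant. By regularity and (\ref{tail}), $\langle O(x)\rangle_a$ is smooth in $x$, and $\dd$ commutes with the expectation.

A lattice translation changes $a$ by the differential of a linear function. By lemma~\ref{ward}, $\langle O(x)\rangle_a$ is therefore periodic. Let $\overline O$ be its average over a unit cell, which is a constant form. Stokes' theorem gives $\overline{\dd O}=0$.

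Write $P_J(\omega)$ for the coefficient of $t_J$ in $\overline{[\omega]}$, viewed as a function of $\xi$.

\begin{lem}\label{three}
Let $\omega$ and $\omega'$ be $\dd_G$-closed.
\begin{itemize}
\item[(i)] The components of $P_J(\omega)$ belong to $I(G)$ and are homogeneous of degree $|J|$.
\item[(ii)] If $\omega$ has total degree less than $2j$, then $P_{\{1,\dots,j\}}(\omega)=0$.
\item[(iii)] $\overline{[\omega\wedge\omega']}=\overline{[\omega]}\wedge\overline{[\omega']}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) In $U_x$ and in $[\omega]^a$, each factor $t_i$ comes with exactly one factor of $\xi$. These expressions are unchanged when $g\in G$ acts simultaneously on $\sigma$, on the lift and on $\xi$. The claim follows from the $G$-invariance of $\tilde\mu$.

(ii) Fix $l\in\{2i-1,2i\}$. Replace $a_i$ by a quadratic $a_i'$ with $\dd a_i'=x_l\,\dd a_i$, and call the new field $a'$. Let $R$ and $R'$ be the coefficients of $t_1\cdots t_j$ in $\langle[\omega]\rangle_a$ and $\langle[\omega]\rangle_{a'}$. Both are closed forms, by (\ref{cw}).

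Up to differentials of quadratic polynomials, translation by $e_l$ turns $a_i'$ into $a_i'+a_i$, and the other unit translations leave it unchanged. Lemma~\ref{ward} and multilinearity give $R'(x+e_l)=R'(x)+R(x)$, and periodicity of $R'$ in the other directions. Thus $R'-x_lR$ is periodic. Its differential, $-\dd x_l\wedge R$, has average zero.

This holds for every $l\le2j$, so the average of $R$ is divisible by $\dd x_1\wedge\dots\wedge\dd x_{2j}$. Its degree is less than $2j$, so it vanishes.

(iii) Let $O=[\omega]$, $O'=[\omega']$ and $y\in\Z^d$. Both forms are closed, and
\[
O'(x+y)-O'(x)=\dd\int_0^1(\iota_yO')(x+sy)\,\dd s .
\]
Hence the cell average of $\langle O(x)\wedge O'(x+y)\rangle_a$ does not depend on $y$. We evaluate it for large $y$.

The constant form $a(z)-a(z-y)$ is the differential of an affine function vanishing at $y$. Cut this function off smoothly between distances $|y|/4$ and $|y|/2$ from $y$, and subtract its differential from $a$. By lemma~\ref{ward} the expectation is unchanged. The new field equals $a(z)$ within $|y|/4$ of $0$ and $a(z-y)$ within $|y|/4$ of $y$. Everywhere it is bounded by $C\dist(z,\{0,y\})$, with $C$ independent of $y$.

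Now cut the field off at distance $N\ll|y|$ from $\{0,y\}$. By lemma~\ref{cum} and (\ref{tail}), the error tends to zero as $N\to\infty$, uniformly in $y$ and in $x$ in the unit cube. For the cut-off field the expectation is
\[
\frac{\tilde\mu\big(O(x)e^{-U}\wedge\tau_y(O'(x)e^{-U})\big)}
{\mu\big(e^{-U}\,\tau_ye^{-U}\big)},
\]
where $O$, $O'$ and $U$ are computed with $a$ cut off at distance $N$ from $0$. The denominator tends to $\mu(e^{-U})^2$ by clustering. Averaged over $y$ in a growing box, the numerator factorises by the mean ergodic theorem.

Letting $N\to\infty$, we find that $\overline{O\wedge O'}$ is the cell average of $\langle O\rangle_a\wedge\langle O'\rangle_a$. Each factor is a closed form on the torus, and so equals its average plus an exact form. This proves (iii).
\end{proof}

\begin{proof}[Proof of theorem~\ref{thmhigh}]
Apply $\omega\mapsto\overline{[\omega]}$ to (\ref{rel}) and take the coefficient of $t_1\cdots t_j$. The term $\dd_G\zeta$ contributes nothing. By (\ref{cw}) and parts (ii) and (iii) of lemma~\ref{three},
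\[
j!\,p(\xi)\,\dd x_1\wedge\dots\wedge\dd x_{2j}
=\sum_b\ \sum_{0<|J|<j}P_J(\omega^{(b)})\wedge P_{J^c}(\omega'^{(b)}).
\]
By part (i), $p$ is decomposable in $I(G)$. This contradicts lemma~\ref{poly}.
\end{proof}

\section{Disorder without topological defects}\label{without}

The converse holds in a strong form. A state is \emph{finitely dependent} if any two sets of spins further apart than some fixed distance are independent.

\begin{thm}\label{thmexist}
Let $\pi_k(M)$ be finite for every odd $k<d$, and let $\delta>0$. There is a periodic, finite-range, $G$-invariant interaction for spins in $M$ which is defect-free and forces the spins on each unit cube to lie within $\delta$ of one another. It has a regular, periodic, $G$-invariant Gibbs state which is finitely dependent.
\end{thm}

Two known ideas lie behind the proof. Maps into a space with finite homotopy groups define a topological field theory \cite{Qu95,ZLW18}, and a symmetry can be extended by finite gauge fields \cite{LRT95,WWW18}. Our task is to realise them with the exact continuous symmetry, with smooth weights, and with no variables other than the spins. Dividing $G$ by the kernel of its action, we assume that it acts faithfully on $M$.

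\subsection{A space with finite homotopy groups}

\begin{lem}\label{F}
There is a path-connected $G$-space $F$, with $\pi_k(F)$ finite for $1\le k<d$, and an equivariant map $u:F\to M$.
\end{lem}

\begin{proof}
For $k<d$ the map $\pi_k(G)\to\pi_k(\tilde M)$ has finite image: its source is finite if $k$ is even, and its target is finite if $k$ is odd. Let $EG$ be the contractible universal $G$-space. Then $EG\times\tilde M$ is a principal $G$-bundle over $BH_0$. By its exact sequence, $\pi_k(\tilde M)\to\pi_k(BH_0)$ has finite kernel for $k<d$.

By section~\ref{basic}, cohomology classes detect the rational homotopy of $BH_0$. We may thus choose finitely many integral classes, of degrees $2\le k_i<d$, such that the composite
\[
EG\times\tilde M\longrightarrow BH_0\longrightarrow\prod_iK(\Z,k_i)
\]
is an isomorphism on $\pi_k\otimes\mathbb Q$ for $2\le k<d$. Here $K(\Z,k)$ is the Eilenberg--MacLane space.

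Let $F$ be the homotopy fibre of the composite. The composite is $G$-invariant, so $G$ acts on $F$ and the projection to $M$ is equivariant. The product has $\pi_1=\pi_d=0$, the group $\pi_1(\tilde M)$ is finite, and all the groups involved are finitely generated. The exact sequence of the fibration now gives the claim.
\end{proof}

\subsection{Weighted fillings of cubes}

A \emph{filling} of a map $\partial[0,1]^n\to F$ is an extension to the cube. For $n<d$, two fillings are in the same \emph{class} if they are homotopic relative to the boundary. If fillings exist there are then $|\pi_n(F)|$ classes. For $n=d$ we place all fillings in a single class.

A \emph{labelling} of a cubical complex assigns an element of $G$ to each vertex, and a label from a finite set $\mathcal A_n$ to each $n$-cell, $1\le n\le d$. Cells are identified with $[0,1]^n$ by the order of the coordinates. The group $G$ acts freely on labellings by left multiplication at the vertices. Put $\Theta(s)=e^{-1/s}$ for $s>0$ and $\Theta(s)=0$ otherwise.

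By induction on $n$ we construct $\mathcal A_n$, a smooth invariant weight $\psi_n\ge0$ on labellings $z$ of the $n$-cube, and maps $\phi_z:[0,1]^n\to F$. A labelling is \emph{allowed} if all its cells have positive weight. We require two properties.
\begin{itemize}
\item[(a)] The map $\phi_z$ is defined for $z$ in an invariant neighbourhood of the closure of the allowed labellings. It is continuous and equivariant in $z$, and restricts on each face to the map of that face.
\item[(b)] Given an allowed labelling of the boundary and a class of fillings of its map, the weights of the labels that realise this class sum to one.
\end{itemize}

For $n=0$, choose $f_0\in F$ with $u(f_0)=o$, and set $\psi_0=1$ and $\phi_g=gf_0$.

For the inductive step, let $B$ be the compact closure of the set of allowed boundary labellings. Cover $B$ by finitely many sets $\{h_i>0\}$, with $h_i$ smooth and invariant. Choose them so small that each has its closure in an open set $T_i\cong G\times\text{ball}$ on which the boundary map is defined.

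At the centre of $T_i$ choose one filling from each class $c$. Extend it over the ball by the homotopy extension property, and then over $T_i$ by equivariance. A homotopy of boundary maps induces a bijection of classes. At every point of $T_i$ these families therefore represent each class exactly once.

Let $\mathcal A_n$ consist of the pairs $(i,c)$, with these families as their maps. For a boundary labelling $b$, set
\[
\psi_n\big(b,(i,c)\big)=\Theta(h_i(b))/Z(b),
\]
where $Z$ is smooth, positive, invariant and equal to $\sum_i\Theta(h_i)$ on $B$. Then (a) and (b) hold.

For a finite complex $Y$, let $W_Y$ be the product of the weights of its cells. We integrate over vertex variables with Haar measure and sum over labels.

\begin{lem}\label{nu}
There is a finitely dependent random labelling of the cubical complex of $\Z^d$ whose law on every box $\Lambda$ has density proportional to $W_\Lambda$.
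\end{lem}

\begin{proof}
We work in $\Z^{d+1}$, giving $(d+1)$-cells no label and weight one. An \emph{expansion} adds to a complex a cell $e'$ and one of its facets $e$, all other faces of $e'$ being already present. Starting from any allowed labelling, the total weight of the added variables is a positive constant depending only on $\dim e$. There are three cases.
\begin{itemize}
\item If $\dim e=0$, it is $|\pi_1(F)|$, by (b) and the connectedness of $F$.
\item If $0<\dim e<d$, exactly one class of fillings of $e$ makes the map on $\partial e'$ null-homotopic. This class has weight one. The cell $e'$ then contributes $|\pi_{\dim e'}(F)|$, or one if $\dim e'=d$.
\item If $\dim e=d$, the other facets of $e'$ supply a filling of $e$, and the total is one.
\end{itemize}
Adding an edge between two existing vertices likewise contributes the constant $|\pi_1(F)|$.

A box is obtained from any smaller box, or from a vertex, by expansions, one layer at a time. An allowed labelling of $\R^d\times\{1\}$ therefore exists, and we fix one. Let $I=[0,1]$. For each cell $e$ of $\R^d$, in order of increasing dimension, perform the expansion $(e\times\{0\},e\times I)$. Sample its variables in proportion to their weight, using independent randomness for each $e$. The outcome on $e\times\{0\}$ depends only on the randomness of $e$ and its faces. The labelling of $\R^d\times\{0\}$ is thus finitely dependent.

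All normalising factors are constants, so the joint law on $\Lambda\times I$ is proportional to $W_{\Lambda\times I}$. Now $\Lambda\times I$ is also obtained from $\Lambda\times\{0,1\}$ by adding one vertical edge and then performing expansions. These are the products with $I$ of the expansions that build $\Lambda$ from a vertex. The sum over the vertical labels is therefore the same for every allowed labelling of $\Lambda\times\{0\}$. What remains is a constant times $W_\Lambda$.
\end{proof}

Although the sampling started from a fixed labelling, its outcome has the marginals $W_\Lambda$. It is consequently invariant under $G$ and translations, and is a Gibbs state for the weights $\psi_n$.

\subsection{Encoding the labels in the spins}

\begin{proof}[Proof of theorem~\ref{thmexist}]
We may take $\delta$ small. An isometry of $M$ that fixes a ball pointwise is the identity, and descending chains of closed subgroups of $G$ terminate. Hence finitely many points within $\delta/12$ of $o$ have trivial common stabiliser. Appending one more arbitrary point of this ball gives infinitely many free orbits in $M^N$, for some $N$.

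At a vertex $v$, let $g_v$ be the group variable, and let $\ell_v$ list the labels of the cells with lowest corner $v$. To each possible list $\ell$ assign one of the free orbits, and a tubular neighbourhood $G\times D$ of it, with $D$ a unit ball \cite{Br72}. Take the tubes to have disjoint closures, with coordinates smooth up to the boundary. Take them so thin that every entry of the tuple with coordinates $(g,w)$ lies within $\delta/6$ of $go$.

Given the labelling of lemma~\ref{nu}, place spins on the finer lattice $L^{-1}\Z^d$ as follows, making all new choices independently.
\begin{itemize}
\item At the sites $v+ie_1/L$, $0\le i<N$, place the tuple with coordinates $(g_v,w_v)$ in the tube of $\ell_v$. Here $w_v$ has density proportional to $\Theta(1-|w|^2)$.
\item At any other site $x$, let $z$ be the labelling of the $d$-cell with lowest corner $\lfloor x\rfloor$. Draw $\sigma_x$ with density proportional to $\Theta(h_x(z,\sigma_x))$. Here $h_x$ is smooth, invariant and periodic in $x$. On the closure of the allowed labellings it is within $\delta/24$ of $\delta/8-\dist(\sigma_x,u\phi_z(x))$.
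\end{itemize}
Such an $h_x$ is obtained by smooth approximation and averaging over $G$. Its normalising integral is smooth and positive on that closure, and we extend it elsewhere as a smooth, positive, invariant function.

The resulting state is $G$-invariant, periodic and finitely dependent. By (a) and compactness, the maps $u\phi_z$ are equicontinuous, and they equal $g_vo$ at each vertex $v$. For large $L$, every spin is therefore within $\delta/3$ of $u\phi_z(x)$, and spins on a common small cube are within $\delta$ of one another. The rule (\ref{interp}) then gives a map $\Phi$ with bounded derivatives.

The labelling can be read off locally from the tuples. Hence the state is Gibbs for the product of the weights $\psi_n$, the two kinds of density above, and the smooth positive Jacobians of the tubes. Let $V$ be minus the logarithm of the factors belonging to one period cell, each tube factor being shared equally among the $2^d$ cells at its vertex. Set $V=+\infty$ if a factor vanishes or a tuple lies outside the tubes.

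Then $V$ is a smooth function plus finitely many terms $c/h$, with $c>0$ and $h$ smooth, and it is finite exactly when all the $h$ are positive. It is thus an interaction. Its derivatives are bounded by polynomials in the $1/h$. Each $1/h$ has all moments, because the density of its arguments is bounded by a multiple of $\Theta(h)$. The state is therefore regular.
\end{proof}

\section{$O(n)$ and RP$^{n-1}$ models}\label{On}

By Serre's theorem \cite{FHT}, $\pi_k(S^{n-1})$ is infinite exactly for $k=n-1$ and, when $n$ is odd, for $k=2n-3$. The same holds for RP$^{n-1}$. The consequences of theorem~\ref{main} are collected in table~\ref{tab}. For $d=2$ they agree with the recent proofs of exponential decay in the nearest-neighbour $O(n)$ models with $n\ge3$ \cite{OAI26,DHY26}, which have no stable defects.

\begin{table}[ht]
\caption{Dimensions in which defects are needed for disorder. In every lower dimension $d\ge2$ there is a finitely dependent defect-free Gibbs state.}\label{tab}
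\begin{center}
\begin{tabular}{|l|c|c|}
\hline\hline
Model & First infinite odd group & Defects needed\\
\hline
$XY$, RP$^1$ & $\pi_1$ & $d\ge2$\\
Heisenberg, RP$^2$ & $\pi_3$ & $d\ge4$\\
$O(4)$, RP$^3$ & $\pi_3$ & $d\ge4$\\
$O(n)$, RP$^{n-1}$, $n$ even & $\pi_{n-1}$ & $d\ge n$\\
$O(n)$, RP$^{n-1}$, $n$ odd & $\pi_{2n-3}$ & $d\ge2n-2$\\
\hline\hline
\end{tabular}
\end{center}
\end{table}

\noindent{\bf Example 1 (the Heisenberg and nematic models in three dimensions)}
Here one may take $F=SO(3)$, for which $\pi_1=\Z_2$ and $\pi_2=0$. The classes of edge fillings form a $\Z_2$ gauge field, as in the isotropic phase of \cite{LRT95}. Theorem~\ref{thmexist} gives a Heisenberg paramagnet without monopoles, and an isotropic phase of rods without monopoles or disclinations. All connected correlations vanish beyond a finite distance, including those of the chirality. The order found in \cite{LaDa89} and the photon of \cite{MoVi04,PaZh23} are therefore not forced by the absence of monopoles. They depend on the model as well.

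\medskip
\noindent{\bf Example 2 (a barrier against defects)}
Let $\sigma_v\in S^{n-1}$, let $s(x)$ be given by (\ref{interp}), and take
\[
E=-\beta\sum_{\langle v,w\rangle}\sigma_v\cdot\sigma_w
+\varepsilon\int|s(x)|^{-2d}\,\dd x,\qquad \beta\in\R,\quad\varepsilon>0 .
\]
Let $V$ be the contribution of a unit cube, with each bond shared equally among its cubes, and let $s_0$ be the minimum of $|s|$ on that cube. Since $s$ is uniformly Lipschitz, $V\ge cs_0^{-d}-C$. The model is thus defect-free, with $\Phi=s/|s|$, and all derivatives of $V$ and $\Phi$ are bounded by powers of $1/s_0$.

On a torus $T$ of even side, the measure is reflection positive in planes of sites. The chessboard estimate \cite{FILS78} gives
\[
\mu_T(e^{V/2})\le\mu_T\Big(\prod_{x\in T}e^{V_x/2}\Big)^{1/|T|}
=\left(\frac{\int e^{-E/2}}{\int e^{-E}}\right)^{1/|T|}\le C .
\]
The last bound holds because $V$ is bounded below, and is bounded above when all spins lie in a small cap. Every infinite-volume limit inherits this bound and, since $e^{-V}$ is continuous, is a Gibbs state. It is regular and invariant.

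Theorem~\ref{thmhigh} therefore applies for all $\beta$ and $\varepsilon$. For $n=3$ or $4$ and $d\ge4$, none of these states is $\gamma$-clustering with $\gamma>2d+3$, even at $\beta=0$. In particular, this defect-free four-dimensional Heisenberg model never mixes exponentially, in line with the prediction of \cite{PaZh23}.

\section{Conclusions}\label{conc}

The homotopy groups that classify topological defects also decide whether a system can be disordered without them. Only infinite groups of odd degree matter. If one of these has degree less than $d$, regular symmetric states of defect-free models have long-range or slowly decaying correlations at every temperature. If none does, a defect-free system can have no correlations at all beyond a finite distance.

Some questions remain. The interactions of theorem~\ref{thmexist} are periodic and involve many spins, so they do not determine the phase diagram of any given nearest-neighbour model. The exponent in theorem~\ref{thmhigh} has not been optimised. Finally, theorem~\ref{thmone} allows discontinuous interactions, such as that of the step model, whereas theorem~\ref{thmhigh} uses smoothness and regularity. It would be interesting to know whether the higher obstructions survive abrupt constraints.

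\end{document}
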